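\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{ques}[theorem]{Question}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fF}{\mathfrak F}
\newcommand{\sx}{\mathsf x}
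\newcommand{\sy}{\mathsf y}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Bet}{\mathrm{Betti}}
\newcommand{\RH}{\mathrm{RH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{A Riemann--Hilbert correspondence for conical integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The de Rham and Betti spaces of a meromorphic Hitchin system are built from connections and local systems on a curve. We show that the curve is not needed. Consider an algebraically completely integrable system over an affine space, with a scaling symmetry and no multiple fibers in codimension one. Its total space may have symplectic singularities. We construct its de Rham deformations and prove that their holomorphic functions of exponential type form a finitely generated algebra. The spectrum is an affine symplectic variety. The de Rham space maps properly and bimeromorphically onto it, and biholomorphically when the period is ample. We also determine the Hilbert function of this algebra: the dimension of the space of functions of type at most $T$ equals the number of Bohr--Sommerfeld fibers of norm at most $T$, singular fibers included.
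\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Bottacin and Markman showed that moduli spaces of meromorphic Higgs bundles are Poisson integrable systems. In the tame case, Lee and Lee \cite{LL} study the individual symplectic leaves. They complete the leaves to algebraically completely integrable systems and, under suitable hypotheses, show that the normalized leaf closures have symplectic singularities. They then transfer information to character varieties by non-abelian Hodge theory.

This last step uses a \emph{Lax representation} in the sense of Boalch \cite[Section~1]{Bo}, that is, a description of the integrable system by Higgs bundles on a curve. Given the curve, one replaces Higgs fields by connections to get a de Rham space. Taking monodromy then gives a transcendental map to an affine Betti space. However, one integrable system usually has many Lax representations, and an abstract system comes with none. Boalch's program is to treat the Lax representation as secondary, like a linear representation of a Lie group.

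\begin{ques}\label{q1}
Does an integrable system have an affine Betti space and a Riemann--Hilbert map even when no Lax representation is given?
\end{ques}

There are reasons to expect so. Kontsevich and Soibelman \cite[Section~6]{KS} predict that an integrable system with central charge has an affine mirror of finite type, whose skeleton is the base of the system. Gaiotto, Moore and Neitzke \cite{GMN} argue that line operators give a distinguished algebra of functions on the twistor deformation of a Seiberg--Witten system. In both pictures, as in the duality conjectures of Fock and Goncharov \cite{FG}, the functions should be counted by integral points.

\begin{ques}\label{q2}
Are the regular functions on the Betti space counted by the integral points of the base of the integrable system?
\end{ques}

We answer both questions affirmatively for the following class of systems.

\begin{definition}\label{def:conical}
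A \emph{conical integrable system} is a projective surjective morphism $h=(h_1,\dots,h_n):X\to B=\C^n$ with the following properties.
\begin{enumerate}
\item $(X,\omega)$ is a variety of dimension $2n$ with symplectic singularities \cite{Be}. The general fiber of $h$ is a Lagrangian abelian variety in the smooth locus.
\item $\C^*$ acts on $X$, and $\omega,h_1,\dots,h_n$ are homogeneous of positive weights.
\item There are no multiple fibers in codimension one: on a resolution of $X$, the multiplicities of the components dominating any given prime divisor of $B$ have greatest common divisor $1$.
\end{enumerate}
\end{definition}

Condition (3) holds if $h$ has a rational section, or if its fibers are reduced in codimension one. Nothing else is assumed about the singular fibers. The motivating examples are the completed leaves of \cite{LL} with nilpotent residues. We reparametrize the action of $\R_{>0}\subset\C^*$ so that $\omega$ has weight $1$, and we write $\Delta_j$ for the weight of $h_j$.

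\subsection{Main results}
The next definition abstracts Simpson's moduli space of $\lambda$-connections \cite{Si}.

\begin{definition}\label{def:hodge}
A \emph{Hodge family} for $X$ is a quasi-projective $\C^*$-variety $\cX$, with a Poisson bracket of weight $-1$ and a Casimir function $\lambda:\cX\to\C$ of weight $1$, such that:
\begin{enumerate}
\item $\lambda^{-1}(0)=X$, all fibers have symplectic singularities, and $\lambda$ is a product projection analytically locally on $\cX$;
\item there is a continuous proper function $\rho:\cX\to[0,\infty)$ with $\rho(tx)=t\rho(x)$ for $t>0$;
\item the period $\fc$, defined below, is \emph{admissible}: on a general fiber of $h$ it agrees with a real ample class of $X$.
\end{enumerate}
The \emph{de Rham space} is $X_\dR=\lambda^{-1}(1)$.
\end{definition}

The functorial resolution $\cY\to\cX$ resolves all fibers simultaneously. We write $Y$ and $Y_\dR$ for its fibers over $0$ and $1$. It is differentiably trivial over $\R$ (see Section~\ref{sec:complex}). By homogeneity the symplectic forms of the fibers satisfy
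\[
[\omega_\lambda]=2\pi i\lambda\,\fc\qquad\text{for a class }\fc\in H^2(Y,\C),
\]
and this class is the \emph{period}.

\begin{theorem}[Theorem \ref{thm:exist}]
Every admissible complex linear combination of Chern classes of line bundles on $X$ is the period of a Hodge family. In particular, Hodge families always exist.
\end{theorem}

A holomorphic function $f$ on $X_\dR$ has \emph{exponential type} if $|f|\le Ce^{C\rho}$ for some $C$. Any two choices of $\rho$ are comparable, so these functions form a well-defined algebra $\cA$.

\begin{theorem}[Theorem \ref{thm:RH}]\label{intro:RH}
For every Hodge family of a conical integrable system, the following hold.
\begin{enumerate}
\item $\cA$ is a finitely generated Poisson algebra, and the affine variety $X_\Bet:=\Spec\cA$ has symplectic singularities.
\item The evaluation map $\RH:X_\dR\to X_\Bet$ is proper, bimeromorphic and Poisson.
\item If $\fc$ is the pullback of an ample class on $X$, then $\RH$ is biholomorphic.
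\end{enumerate}
\end{theorem}

To answer Question~\ref{q2}, let $\eta$ be the contraction of $\omega$ with the Euler vector field, so that $d\eta=\omega$. On every fiber $Y_b$ of $Y\to B$, smooth or not, $\eta$ defines a class $\eta_b\in H^1(Y_b,\C)$. The \emph{Bohr--Sommerfeld points} are
\[
B(\Z)=\{b\in B\mid \im\eta_b\in H^1(Y_b,\Z)\}.
\]
On a smooth fiber, let $R(b)$ be the Hodge norm of $\im\eta_b$ for the polarization $\fc$, normalized as in Section~\ref{sec:fibers}. The function $R$ extends continuously to $B$. It has weight $1$ and is positive away from $0$. Choose $\rho$ with $\rho|_X=R\circ h$, and put
\[
\cA_T=\Big\{f\in\cA\ \Big|\ \limsup_{\rho\to\infty}\frac{\log|f|}{\rho}\le T\Big\}.
\]
This space does not depend on the extension $\rho$.

\begin{theorem}[Theorem \ref{thm:count}]\label{intro:count}
For every $T\ge0$,
\[
\dim\cA_T=\#\{b\in B(\Z)\mid R(b)\le T\}<\infty.
\]
\end{theorem}

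Each Bohr--Sommerfeld fiber therefore contributes exactly one function, however singular it is. The nilpotent cone $h^{-1}(0)$ contributes the constants.

\begin{example}
Let $X=T^*E$ with $E=\C/\Z[i]$, $\omega=da\wedge dz$ and $h=a$. For the principal polarization we may take $\omega_\lambda=d(a+\pi\lambda\bar z)\wedge dz$. Then $X_\dR$ is the universal vector extension of $E$, and $\cA$ is spanned by the functions $\exp(\mu a+\pi\mu\bar z-\pi\bar\mu z)$ with $\mu\in\Z[i]$. Such a function has type $|\mu|$. On the other side, $R(a)=|a|$ and $B(\Z)=\Z[i]$. Here Theorem~\ref{intro:RH} is Serre's biholomorphism $X_\dR\cong(\C^*)^2$.
\end{example}

For moduli of parabolic connections, properness of the monodromy map is a theorem of Inaba \cite{In}. The recent results of Su on character varieties \cite{Su1,Su2}, and the constructions of bases in \cite{GHKK,BL}, start from an algebraic model of the Betti or cluster variety. In our setting this model has to be found, and at the outset we have no nonconstant holomorphic function on $X_\dR$. We do not identify $X_\Bet$ with the Floer-theoretic mirror of \cite{KS}, and we do not single out a canonical basis of $\cA$.

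Our functions come from a Witten deformation \cite{Wi} of the $\db$-complex as $\lambda\to0$. Localization at smooth Bohr--Sommerfeld fibers is familiar from geometric quantization \cite{FFY,CS,HY}. The difficulty is to pass through singular fibers whose structure is unknown. We do this by replacing $\cO$ with the Koszul complex of the graph of $h$. A singular fiber then enters only through its coherent cohomology, which is controlled by the theorems of Matsushita and Takegoshi. No hyperk\"ahler metric is used.

\subsection{Applications to Betti moduli spaces}
When the Hodge family is a moduli space of logarithmic $\lambda$-connections with proper bimeromorphic monodromy map, $X_\Bet$ is the normalized character variety (Proposition~\ref{prop:compare}). Theorem~\ref{intro:count} then counts its regular functions in terms of the Hitchin base. In general, for an ample period, $X_\Bet$ has the same analytic singularities as $X$ (Corollary~\ref{cor:iso}). This is an abstract form of the isosingularity principle mentioned at the end of the introduction of \cite{LL}.

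\section{Conical integrable systems and Hodge families}
Throughout, $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Cohomology of the fibers}\label{sec:fibers}
Let $\pi:Y\to X$ be the functorial resolution. Vector fields and the $\C^*$-action lift to $Y$. We keep the names $h,\omega,\eta$ on $Y$, and write $Y_U=h^{-1}(U)$. Let $B^\circ\subset B$ be the open set over which $h$ is smooth and $\pi$ is an isomorphism. By a smooth fiber we mean a fiber over $B^\circ$.

Fix a K\"ahler form $\kappa$ on $Y$. When a Hodge family is given, we choose $\kappa$ to represent $\fc$ on the smooth fibers. Define vector fields $H_j$ by $\iota_{H_j}\omega=-dh_j$, and put
\[
\beta_j=[2\pi i\,\iota_{H_j}\kappa]\in H^1(Y,\cO_Y).
\]
On the first cohomology of a smooth fiber set
\[
Q(\alpha,\alpha')=n\int\alpha\wedge\alpha'\wedge\kappa^{n-1}\Big/\int\kappa^n .
\]
The \emph{Hodge norm} is given by $\|\re\alpha\|^2=Q(\re\alpha,\im\alpha)$ for $\alpha$ of type $(1,0)$. Up to a constant, it is the least $L^2$-norm of a representative. Hence classes represented by a fixed smooth form on $Y_U$ have Hodge norm locally bounded on $U$, even near the singular fibers. Contracting $\alpha\wedge\kappa^n=0$ with $H_j$ gives
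\begin{equation}\label{eq:pair}
Q(\alpha,\beta_j)=2\pi i\,\alpha(H_j)\qquad\text{for holomorphic }\alpha .
\end{equation}

For smooth $X$, parts (1) and (2) below are due to Matsushita \cite{Ma1,Ma2}; see also \cite{Sc}.

\begin{lemma}\label{lem:fibers}
\leavevmode
\begin{enumerate}
\item $R^ph_*\cO_Y$ is free, with basis the products $\beta_I=\beta_{i_1}\cdots\beta_{i_p}$, $i_1<\dots<i_p$.
\item The form $\omega$ vanishes on the smooth locus of every subvariety of a fiber.
\item Let $U\subset B$ be a ball and $\gamma\in H^1(Y_U,\R)$. Let $P_\gamma$ be the unitary flat line bundle with connection $d+2\pi i\gamma$. If $\gamma$ is integral on a smooth fiber, then it is integral on $Y_U$. Otherwise $Rh_*P_\gamma=0$.
\item $\Delta_j\ge1$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Takegoshi's theorem \cite{Ta} says that $R^ph_*(K\otimes P)$ is torsion free, for a proper surjective map from a connected K\"ahler manifold and a semipositive line bundle $P$. The singularities of $X$ are rational and $K_X$ is trivial. So $R\pi_*K_Y=R\pi_*\cO_Y=\cO_X$, and $P_\gamma$ is pulled back from $X$. Thus all $R^ph_*P_\gamma$, including $R^ph_*\cO_Y$, are torsion free.

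(1) Fiber integration against $\omega^n/dh_1\cdots dh_n$ gives a map $R^nh_*\cO_Y\to\cO_B$. It sends $\beta_1\cdots\beta_n$ to a nonzero multiple of $\int_{Y_b}\kappa^n$, which is constant. Over $B^\circ$ a local section of $R^ph_*\cO_Y$ is uniquely of the form $\sum a_I\beta_I$. Multiplying by the complementary products and integrating shows that the $a_I$ extend holomorphically. By torsion-freeness the identity then holds everywhere.

(2) The class of $\bar\omega$ in $R^2h_*\cO_Y$ vanishes generically, hence identically. Pull back to a resolution of the subvariety and use the Hodge decomposition.

(3) A nontrivial unitary flat line bundle on an abelian variety has no cohomology. With torsion-freeness, this gives the second assertion. If $P_\gamma$ is trivial on the smooth fibers, then over $U\cap B^\circ$ it comes from a local system on the base. Its monodromy around a branch of $B\setminus B^\circ$ is killed by each multiplicity in Definition~\ref{def:conical}(3), so it is trivial. Hence $P_\gamma$ has trivial holonomy.

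(4) The Hodge norm of $\beta_j|_{Y_b}$ is nonzero, homogeneous of weight $\Delta_j-1$, and bounded near $0$.
\end{proof}

Applying (3) to all real multiples of $\gamma$ shows that $\gamma$ is determined by its restriction to a smooth fiber.

\subsection{Construction of Hodge families}
The following is a graded version of Kaledin's twistor deformation \cite{Ka}. The groups $H^p(X,\cO_X)$ do not vanish here, but they have no negative weights.

\begin{theorem}\label{thm:exist}
Every admissible class $\fc=\sum_a c_a\,c_1(L_a)$, with $c_a\in\C$ and $L_a\in\operatorname{Pic}X$, is the period of a Hodge family.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:fibers}(1) and (4), the group $H^2(X,\cO_X)$ has no negative weights.

\emph{The formal family.} Linearize the $L_a$ and trivialize them by homogeneous sections on an invariant affine cover $(U_i)$. Let $g^a_{ij}$ be the transition functions. We glue the trivial formal deformations of the $U_i$ by Poisson automorphisms
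\[
\exp\Big\{\pm\lambda\sum_ac_a\log g^a_{ij}+\sum_{k\ge2}\lambda^kf^{(k)}_{ij},\ \cdot\ \Big\},
\]
where $f_{ij}^{(k)}$ has weight $1-k$. The cocycle condition holds to first order. Commutators of these vector fields are Hamiltonian vector fields of regular functions. So the obstruction at order $k\ge2$ is a \v Cech $2$-cocycle of functions of weight $1-k$. It is a coboundary, which determines a choice of $f^{(k)}_{ij}$. The derivative of $[\omega_\lambda]$ is represented by $\pm\sum c_a\,d\log g^a_{ij}$, and we choose the sign that makes it $2\pi i\fc$.

\emph{Algebraization.} Take a linearized ample line bundle $L$ with $H^1(L^k)=0$ for $k\ge1$, whose section ring is generated in degree one over $\C[B]$. It extends equivariantly to the formal family, because the obstructions have negative weight. Let $M_k$ be the span of the homogeneous formal sections of $L^k$. For $k\ge1$ this is a free graded $\C[\lambda]$-module with $M_k/\lambda=H^0(L^k)$.

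Choose an integer $m$ larger than the weights of a set of $\C[B]$-generators of $H^0(L)$. Let $S_k\subset M_k$ be the $\C[\lambda]$-span of the elements of weight at most $km$, and let $S_0=\C[\lambda]$. The ring $S/\lambda=\bigoplus_kH^0(L^k)_{\le km}$ is finitely generated. By the graded Nakayama lemma, so is $S$. After replacing $L$ by a power, $S$ is generated over $\C[\lambda]$ by sections $s_a\in S_1$ of weights $w_a\le m$.

Let $\cX\subset\Proj S$ be the open set where some $s_a$ with $w_a<m$ is nonzero. For such $s_a$, the degree zero part of $(S/\lambda)[s_a^{-1}]$ is the full ring of functions on $\{s_a\ne0\}\subset X$. So $\cX$ is flat over $\C$ with central fiber $X$, and its completion is the formal family. Every point of $\cX$ has a limit in $X$ as $t\to0$. Therefore an invariant closed subset that misses $X$ is empty.

The function $\mu=\sum w_a|s_a|^2/\sum|s_a|^2+|\lambda|^2$ increases strictly along nontrivial $\R_{>0}$-orbits. For $m'$ slightly below $m$, the set $\{\mu\le m'\}$ is compact in $\cX$. Its interior meets every orbit and contains the fixed points. Hence $\rho(x)=\inf\{t\mid\mu(t^{-1}x)\le m'\}$ is continuous, proper and homogeneous.

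\emph{The Poisson structure.} On the chart defined by a section of lowest weight, all functions have nonnegative weight. Homogeneous formal functions are therefore regular there, and the bracket is algebraic on this chart. It is regular on the completion along $X$, hence near $X$ by faithful flatness, hence everywhere.

The ideal of values $\partial(\lambda)$, for local derivations $\partial$, becomes the unit ideal after completion. So it is the unit ideal, and the flows of such derivations give the local product structure. In particular all fibers have rational Gorenstein singularities. The Pfaffian of the bracket is a section of the relative anticanonical bundle with no zero on $X$, so it has no zero. By Namikawa's criterion \cite{Na}, the fibers have symplectic singularities.
\end{proof}

\section{The affine geometry of the base}
\subsection{Periods and affine functions}
The class $\eta_b\in H^1(Y_b,\C)$ is defined by integrating $\eta$ over subanalytic loops. It is well defined by Lemma~\ref{lem:fibers}(2) and Stokes' theorem. Write $\eta_b=\sx(b)+i\sy(b)$.

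We recall the special K\"ahler geometry of $B^\circ$ \cite{Fr}. The Gauss--Manin derivative of $\eta_b$ along $v\in T_bB$ is the contraction of $\omega$ with a lift of $v$. This is a holomorphic $1$-form with value $v_j$ on $H_j$. Also $\eta(H_j)=\Delta_jh_j$. By \eqref{eq:pair}, on bounded subsets of $B^\circ$,
\begin{equation}\label{eq:lower}
|v|\le C\|v\sx\|,\qquad |b|\le CR(b),
\end{equation}
where $v\sx$ is the derivative of $\sx$ and $R^2=Q(\sx,\sy)$. Since $Q(\eta_b,d\eta_b)=0$, we have $d(R^2/2)=Q(d\sx,\sy)$.

For $\gamma\in H^1(Y_U,\R)$ put
\[
Z_\gamma=Q(\eta_b,\gamma),\qquad \ell_\gamma=\re Z_\gamma=Q(\sx,\gamma).
\]
The function $Z_\gamma$ is locally bounded, so it extends holomorphically to $U$. By \eqref{eq:pair} and torsion-freeness,
\begin{equation}\label{eq:dZ}
\sum_j\partial_jZ_\gamma\,\beta_j=2\pi i\,\gamma^{0,1}\quad\text{in }R^1h_*\cO_Y .
\end{equation}

We call $\ell_\gamma+\text{const}$ an \emph{affine function}. A real function $g$ is \emph{adapted} if it is locally of the form $\Phi(\ell_{\gamma_1},\dots,\ell_{\gamma_m})$ with $\Phi$ smooth. Its \emph{gradient} is $\grad g(b)=\sum\partial_i\Phi\cdot\gamma_i\in H^1(Y_b,\R)$. Over $B^\circ$ it satisfies $dg=Q(d\sx,\grad g)$. The function $R^2/2$ need not be smooth or adapted at singular fibers, but we set $\grad(R^2/2)=\sy$ everywhere.

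Near a singular fiber, nonzero integral classes can have small Hodge norm. We therefore also use a \emph{flat norm} $|\cdot|$ on $H^1(Y_b,\R)$, for $b$ in a bounded subset of $B^\circ$. It is obtained from constant norms in flat frames on finitely many sectors; see Appendix~\ref{app}. In this norm $Q$ is bounded, local sections of $R^1h_*\R$ are locally bounded, and nonzero integral classes have norm at least $1$. The next proposition is proved in the appendix.

\begin{proposition}\label{prop:periods}
Let $b_0\in B$.
\begin{enumerate}
\item $|\eta_b-\eta_{b_0}|\to0$ as $b\to b_0$ in $B^\circ$. In particular, $R$ extends continuously to $B$.
\item For a dense set of $b$ near $b_0$ there is a path $b(s)$, $s\ge0$, in $B^\circ$ that starts at $b$ and tends to $b_0$, with the following property. At each of its points, let $\theta=-db/ds$ and let $\Lambda=\int_s^\infty\|d\sx/ds\|\,ds$ be the remaining Hodge length. Then
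\begin{gather*}
|\theta|\le C|b-b_0|,\qquad \theta|b-b_0|^2\ge|b-b_0|^2,\qquad|\theta\sx|\le C,\\
Q\big(\theta\sx,\ \sy(b)-\sy(b_0)\big)\ge\tfrac12\Lambda\|\theta\sx\| .
\end{gather*}
\end{enumerate}
\end{proposition}

\subsection{Convexity}
Let $g$ be adapted with compact support. The Hodge norms of the $\gamma_i$ are locally bounded, so $|\ell_{\gamma_i}(b)-\ell_{\gamma_i}(b_0)|\le C\Lambda$. Hence
\[
\|\grad g(b)-\grad g(b_0)\|\le C_g\Lambda
\]
for $b$ near $b_0$, with $C_g$ independent of $b_0$. We call $g$ \emph{small} if we can take $C_g\le1/4$. A \emph{potential} is a function
\[
G=N(R^2/2+g),\qquad N\ge1,\quad g\text{ small}.
\]
A point $b$ is \emph{$G$-integral} if $\grad G(b)\in H^1(Y_b,\Z)$. For $G=R^2/2$ these are the points of $B(\Z)$.

\begin{lemma}\label{lem:convex}
Let $G$ be a potential. Let $\ell$ be the affine function with the same value and the same gradient $\gamma$ as $G$ at $b_0$. Near $b_0$, each of
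\[
\theta(G-\ell),\qquad G-\ell,\qquad|\grad G-\gamma|
\]
is at least $c|b-b_0|^2$ wherever it is defined. The $G$-integral points form a closed discrete set. On a compact set that avoids them, $\grad G$ stays at positive flat distance from the integral classes.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:periods}(2) and \eqref{eq:lower},
\[
\theta(G-\ell)=Q(\theta\sx,\grad G-\gamma)\ge\tfrac N4\Lambda\|\theta\sx\|\ge c|b-b_0|^2 .
\]
Integration along the path gives the second bound, and $|\theta\sx|\le C$ gives the third. Both extend from the dense set by continuity.

By Proposition~\ref{prop:periods}(1), $|\grad G-\gamma|\to0$ at $b_0$. By Lemma~\ref{lem:fibers}(3), the distance from $\grad G$ to the integral classes therefore tends to zero at $b_0$ if $b_0$ is $G$-integral, and stays bounded below otherwise. In the first case this distance equals $|\grad G-\gamma|$ near $b_0$. The third bound then shows that $b_0$ is isolated.
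\end{proof}

We use the regularized maximum and Richberg's gluing procedure \cite[I.5.18, I.5.21]{De}. A regularized maximum is smooth, and its partial derivatives are nonnegative with sum $1$. It ignores arguments that lie below the maximum by more than a prescribed amount.

\begin{lemma}\label{lem:approx}
\leavevmode
\begin{enumerate}
\item Given $\epsilon>0$ and a compact subset of $B\setminus0$, there is an adapted function $r$ of weight $1$ on $B\setminus0$ with $|r/R-1|<\epsilon$, and with $|\grad r-\sy/R|<\epsilon$ over that subset.
\item Every $b_0\ne0$ is $G$-integral for some potential $G$, with $g$ uniformly as small as we wish.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $R(b_0)=1$ and $\ell=\ell_{\sy(b_0)}$. This function extends with weight $1$ to a cone around the ray of $b_0$. Lemma~\ref{lem:convex} gives $R^2/2>\ell-1/2$ on a punctured neighborhood of $b_0$. Restricting to $\{R=1\}$, we see that $\ell<R$ on a narrow cone, except on the ray, where $\ell=R$.

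Narrow the cone until $|\sy(b_0)-\sy/R|<\epsilon$ over the compact subset. Choose $0<\delta<\epsilon$ with $e^\delta\ell<R$ on the boundary of the cone. Finitely many of the sets $\{e^\delta\ell>R\}$ cover $B\setminus0$. Define $\log r$ as the regularized maximum of those functions $\delta+\log\ell$ that are defined at the given point. Near the boundary of its cone, each of them lies strictly below another one. So $r$ is adapted if the regularization is fine enough. The estimates hold with $O(\epsilon)$ in place of $\epsilon$.

(2) Let $\ell$ be the affine function of Lemma~\ref{lem:convex} for $R^2/2$ at $b_0$. For small $\epsilon$, the adapted function $r^2/2-\ell$ is smaller at $b_0$ than on the boundary of a fixed small ball. Composing it with a cutoff gives a compactly supported adapted function $\chi$ equal to $1$ near $b_0$. Take $g=\chi\ell_\gamma$, where $\gamma\in H^1(Y_{b_0},\R)$ is close to $0$ and $\sy(b_0)+\gamma$ is rational. Let $N$ be a denominator.
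\end{proof}

\section{Holomorphic functions on the de Rham space}
Fix a Hodge family. In this section $\lambda$ is real, nonnegative and small.

\subsection{The Koszul complex of the graph}\label{sec:complex}
The zero set of $\rho$ is $h^{-1}(0)$. On its complement in $\cY$, the group $\R_{>0}$ acts freely and properly with compact quotient. On the part of $\cY$ over $\R$, lift $\partial/\partial\lambda$ to a smooth vector field that has weight $-1$ outside a compact set. This vector field is complete. Its flow identifies the fibers with $(Y,J_\lambda)$, for a smooth family of complex structures $J_\lambda$. Outside a fixed compact set, multiplication by $t\ge1$ is holomorphic from $J_\lambda$ to $J_{t\lambda}$.

For $\lambda>0$, scaling identifies $(Y,J_\lambda)$ with $Y_\dR$. By uniform continuity and homogeneity, the function $\rho$ on $Y_\dR$ then satisfies
\begin{equation}\label{eq:rho}
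\lambda\rho=R\circ h+o(1)\,(1+R\circ h)\qquad\text{as }\lambda/(1+R\circ h)\to0 .
\end{equation}

The map $h$ is not holomorphic for $J_\lambda$. Put $\beta^\lambda_j=\lambda^{-1}\db_\lambda h_j$, which is smooth up to $\lambda=0$. The $(0,1)$-vectors of $J_\lambda$ lie in the kernel of $\omega_\lambda=\omega+\lambda\dot\omega+\cdots$. Differentiating this condition gives $\beta^0_j=(\iota_{H_j}\dot\omega)^{0,1}$. Since $[\dot\omega]=2\pi i\fc$, this form represents $\beta_j$ on smooth fibers, hence in $R^1h_*\cO_Y$. From now on $\beta_j$ denotes the form $\beta^0_j$.

Give $Y$ a Hermitian metric that is homogeneous of weight $2\max_j\Delta_j$ outside a compact set. It is complete and has bounded geometry. The forms $dh_j$ and $\beta_j^\lambda$ are bounded. Identify the $(0,1)$-forms of $J_\lambda$ with those of $J_0$ by projection. By homogeneity, $\db_\lambda-\db_0$ and $\beta_j^\lambda-\beta_j$ have coefficients that are uniformly $O(\lambda)$, together with their derivatives.

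On $Y\times B$, consider the exterior algebra generated by the $(0,1)$-forms of $Y$, by symbols $\varepsilon_1,\dots,\varepsilon_n$ of degree $1$, and by symbols $e_1,\dots,e_n$ of degree $-1$. Put $w=b-h(x)$, let $\iota_we_j=w_j$, and define the derivation
\[
D=\db_\lambda+\lambda\sum_j\beta^\lambda_j\frac{\partial}{\partial b_j}+\lambda\sum_j\varepsilon_j\frac{\partial}{\partial\bar b_j}+\iota_w .
\]
In the coordinates $(x,w)$, with $\lambda\varepsilon_j=\db\,\bar b_j$, this is the Dolbeault--Koszul resolution of $\{w=0\}$ in the complex manifold $(Y,J_\lambda)\times\C^n$. Thus $D^2=0$. On a neighborhood of the graph $\{w=0\}$, the cohomology of $D$ in degree zero is the space of holomorphic functions on $(Y,J_\lambda)$. This holds for smooth sections and for locally $L^2$ sections.

We localize near the graph by a standard device; see \cite{An}. Let $\chi$ be a cutoff equal to $1$ near the graph, and let $s=\sum\bar w_je_j/|w|^2$. Then $Ds-1$ is nilpotent. Put
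\begin{equation}\label{eq:thom}
\nu=(1-\chi)\,s\,(Ds)^{-1},\qquad\Theta=1-D\nu .
\end{equation}
The element $\Theta$ is closed, equals $1$ near the graph, and is supported in the support of $\chi$. Multiplication by $\Theta$ is homotopic to the identity. The same construction works for any smoothly varying Hermitian norm of $w$.

\begin{lemma}\label{lem:formal}
Let $U$ be a ball and $\gamma$ a closed real $1$-form on $Y_U$. There is a formal series $\Gamma=Z_\gamma(b)/\lambda+\Gamma_0+\lambda\Gamma_1+\cdots$ with $D\Gamma=2\pi i\,\gamma^{0,1}_{J_\lambda}$. Its coefficients are smooth elements of degree zero on $Y_U\times U$, written in terms of $d\bar b_j:=\lambda\varepsilon_j$.
\end{lemma}

\begin{proof}
Expand $D=D^{(0)}+\lambda D^{(1)}+\cdots$, keeping the $d\bar b_j$ fixed. The cohomology of $D^{(0)}$ is $H^*(Y_U,\cO)$. By Lemma~\ref{lem:fibers}(1) this is the algebra of holomorphic forms on $U$, with $\beta_j$ in the role of $db_j$. The operator $D^{(1)}$ induces a derivation of square zero that sends $f$ to $\sum\partial_jf\,\beta_j$. So it induces the de Rham differential.

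Let $a=a_0+\lambda a_1+\cdots$ be closed of degree one. Then $[a_0]$ is a closed $1$-form on $U$, say $dZ$. For a suitable $\Gamma'$ we get $a-D(Z/\lambda+\Gamma')=\lambda a'$, where $a'$ is again closed. Now iterate. For $a=2\pi i\gamma^{0,1}_{J_\lambda}$, equation \eqref{eq:dZ} lets us start with $Z=Z_\gamma$.
\end{proof}

\subsection{The characteristic set}
For $(b,\xi)\in B\times\C^n$ consider the complex on $Y$ given by
\[
F(b,\xi)=\db_0+\sum_j\xi_j\beta_j+\iota_{b-h},\qquad\text{and put}\quad\fF=F+F^* .
\]
It acts on the algebra generated by the $(0,1)$-forms and the $e_j$. Let $\|u\|_1$ be the sum of the Sobolev $H^1$-norm on $Y$ and $\||h|u\|$. The square of $\iota_h+\iota_h^*$ is $|h|^2$, and its anticommutator with $\db+\db^*$ is bounded. Hence
\[
\|u\|_1\le C(\|\fF u\|+\|u\|).
\]
The metric is complete and $h$ is proper, so $\fF$ is self-adjoint with compact resolvent. Changing $(b,\xi)$ changes it by a bounded operator. By the construction \eqref{eq:thom}, its kernel is the cohomology of $F$ on any neighborhood of $Y_b$. The \emph{characteristic set} is the closed set
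\[
\Ch=\{(b,\xi)\mid\ker\fF(b,\xi)\ne0\}.
\]

\begin{lemma}\label{lem:char}
Let $U$ be a ball and $\gamma\in H^1(Y_U,\R)$.
\begin{enumerate}
\item If $\gamma$ is not integral, the graph of $dZ_\gamma$ is disjoint from $\Ch$.
\item Suppose that $\gamma$ is integral. Locally on $U$ there is a smooth family $s(b)$ of compactly supported $F(b,dZ_\gamma(b))$-closed elements of degree zero, such that the $s(b)\beta_I$ form a basis of the cohomology. The graph of $dZ_\gamma$ is an open subset of $\Ch$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the leading term in Lemma~\ref{lem:formal}, multiplication by $\exp\Gamma_0(\cdot,b)$ conjugates $F(b,dZ_\gamma(b))$ to $\db_0+2\pi i\gamma^{0,1}+\iota_{b-h}$ on $Y_U$. The latter complex computes the derived fiber of $Rh_*P_\gamma$ at $b$. Lemma~\ref{lem:fibers} now gives (1). It also gives the basis in (2), where $s(b)$ is $\exp(\Gamma_0-2\pi i\int\gamma)$ cut off as in \eqref{eq:thom}.

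The dimension of $\ker\fF$ is constant along the graph, so the rest of the spectrum is locally bounded away from zero. Adding $\xi'$ to $\xi$ perturbs $\fF$ by $O(|\xi'|)$. Multiplication by $\sum\xi'_j\beta_j$ is exact on the exterior algebra. Hence the compression of the perturbation to $\ker\fF$ has an inverse of norm $O(|\xi'|^{-1})$. The Schur complement differs from this compression by $O(|\xi'|^2)$. So the perturbed operator is invertible for small $\xi'\ne0$.
\end{proof}

Let $k$ be a smooth real function on $B$. A point $b$ is \emph{characteristic} for $k$ if $(b,2\partial k(b))\in\Ch$. By Lemma~\ref{lem:char}, for adapted $k$ this means that $\grad k(b)$ is integral. A \emph{well} of $k$ is a point $p$ near which
\[
k=\ell_\gamma+\sigma|b-p|^2+\text{const},\qquad\gamma\text{ integral},\quad\sigma>0 .
\]
We call $k$ a \emph{good weight} if its characteristic points are finitely many wells, and if outside a compact set it is a constant plus a function of weight $1$.

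\begin{proposition}\label{prop:weights}
Let $G=N(R^2/2+g)$ be a potential. Let $0<T_0<T_1$ be such that $\operatorname{supp}g\subset\{R<T_0\}$ and $\{T_0\le R\le T_1\}$ contains no $G$-integral point. Let $b_1,\dots,b_m$ be the $G$-integral points in $\{R<T_0\}$, and let $\epsilon>0$. For all $p_i$ close enough to $b_i$ there is a good weight $k$, depending smoothly on the $p_i$, whose wells are exactly $p_1,\dots,p_m$. It satisfies $|k-G|<\epsilon$ on $\{R\le T_0\}$, and $|k/(NT_1R)-1|<\epsilon$ near infinity.
\end{proposition}

\begin{proof}
Let $\ell_i$ be the affine function of Lemma~\ref{lem:convex} at $b_i$, with gradient $\gamma_i$. Choose disjoint closed balls $U_i\subset\{R<T_0\}$ around the $b_i$ on which that lemma applies and $|\grad G-\gamma_i|<1/4$. Choose a small $\delta>0$ with $G-\ell_i>3\delta$ on $\partial U_i$. Then choose smaller balls $U_i'$ on which $G-\ell_i<\delta/3$.

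Let $\phi$ be smooth and convex, with $\phi(t)=t^2/2$ for $t\le T_0$ and $\phi'(t)=T_1$ for $t\ge T_1$. The gradient of $N(\phi(R)+g)$ is integral only at the $b_i$. Indeed, where $R\ge T_0$, it equals the gradient of $G$ at the point of the same ray with norm $\phi'(R)\in[T_0,T_1]$.

Put $k_0=N(\phi(r)+g)$, where $r$ is a sufficiently close approximation from Lemma~\ref{lem:approx}. By Lemma~\ref{lem:convex} we can arrange the following:
\begin{itemize}
\item $\grad k_0$ is nowhere integral outside the $U_i'$;
\item $|k_0-G|<\delta/3$ on $\{R\le T_0\}$;
\item on $U_i\setminus U_i'$ we have $|\grad k_0-\gamma_i|<1/2$ and $\theta(k_0-\ell_i)\ge c$.
\end{itemize}
The first condition needs checking only on a compact set, by homogeneity. The last uses the bound $|\theta\sx|\le C$.

Outside the $U_i$ set $k=k_0$. On $U_i$ let $k$ be the regularized maximum of $k_0$ and
\[
\ell_i+\delta+\sigma|b-p_i|^2 .
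\]
For small $\sigma$ it equals the second function on $U_i'$ and the first near $\partial U_i$. So $k$ is smooth.

For $\sigma=0$ the function $k$ is adapted, and on $U_i$ its gradient is within $1/2$ of $\gamma_i$. Its characteristic covectors over $U_i$ therefore lie on the graph of $dZ_{\gamma_i}$. This graph is open in the closed set $\Ch$, so the same is true for small $\sigma>0$. Thus the characteristic points in $U_i$ are the critical points of $k-\ell_i$.

On $U_i\setminus U_i'$, the derivative $\theta(k-\ell_i)$ is a convex combination of $\theta(k_0-\ell_i)$ and $\sigma\theta|b-p_i|^2$. Both are bounded below by a positive constant when $p_i$ is close to $b_i$. Since $\theta$ is bounded and defined on a dense set, there is no critical point in this region. In $U_i'$ the only critical point is $p_i$.
\end{proof}

\subsection{The spectral estimate}
Fix a good weight $k$ with wells $p_1,\dots,p_m$. Declare the $\varepsilon_j$ and $e_j$ orthonormal, and use the norm $\|u\|^2=\int_{Y\times B}|u|^2e^{-2k(b)/\lambda}$.

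At a well $p_i$ with integral class $\gamma$, truncate the series of Lemma~\ref{lem:formal} at a high order and put
\[
g_i=a_i(\lambda)\,\chi(b)\,\Theta\,\exp\Big(\Gamma-2\pi i\int\gamma\Big).
\]
Here $\chi$ is a cutoff near $p_i$, and $\Theta$ has small support. The constant $a_i(\lambda)$ is chosen so that the scalar part of $e^{-k/\lambda}g_i$ has size $\lambda^{-n/2}e^{-\sigma|b-p_i|^2/\lambda}$ on the graph near $p_i$. Then $\|g_i\|$ is bounded above and below. For any given $M$, we can truncate so that $Dg_i$ and its first $M$ derivatives are $O(\lambda^Me^{k/\lambda})$.

\begin{proposition}\label{prop:gap}
Let $B'\subset B$ be compact. For small $\lambda$ and every $u\in C_c^\infty(Y\times B')$ of degree $0$ or $1$,
\[
\lambda\|u\|^2\le C\Big(\|Du\|^2+\|D^*u\|^2+\lambda\sum_i|\langle u,g_i\rangle|^2\Big).
\]
For the weights of Proposition~\ref{prop:weights}, the estimate is locally uniform in the $p_i$.
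\end{proposition}

\begin{proof}
Put $\fD=D+D^*$. Commutators of $\fD$ with functions of $b$ are $O(\lambda)$. Using a partition of unity that is constant near the wells, we may assume that $u$ is supported over a ball of small radius $r_0$. Its center $p$ is either a well or not characteristic. Put $z=b-p$, and let $\nabla$ denote differentiation in $b$.

Write $k=\re Z+q+\text{const}$. At a well take $Z=Z_\gamma$ and $q=\sigma|z|^2$. Otherwise take $Z$ linear, with $dq(p)=0$. Conjugation by $e^{(Z+q)/\lambda}$ removes the weight and turns $D$ into
\begin{equation}\label{eq:conj}
F(b,dZ(b))+\sum_j\beta_j(\lambda\partial_j+\partial_jq)+\sum_j\varepsilon_j(\lambda\db_j+\db_jq)+E ,
\end{equation}
where $\|Eu\|+\|E^*u\|\le C\lambda(\|u\|_1+\|\lambda\nabla u\|)$. Let $\Pi$ be the orthogonal projection onto the kernel of $\fF=\fF(p,dZ(p))$, and set
\[
S=\|zu\|+\sqrt\lambda\,\|u\|,\qquad T=\|\lambda\nabla u\|+\|(1-\Pi)u\|_1 .
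\]

\emph{Step 1: frozen coefficients.} Drop $E$ and freeze the coefficients at $p$. In the resulting operator $\fD_p$, the part involving the $\varepsilon_j$ anticommutes with the rest. Its square is $-\lambda^2\sum\partial_j\db_j$. Hence $\|\lambda\nabla u\|\le C\|\fD_pu\|$, and therefore $\|\fF u\|\le C\|\fD_pu\|$. Restoring the coefficients gives
\begin{equation}\label{eq:step1}
T\le C(\|\fD u\|+S).
\end{equation}
If $p$ is not characteristic, then $\Pi=0$ and $S\le(r_0+\sqrt\lambda)T$. Thus $\|u\|\le C\|\fD u\|$, and we are done.

\emph{Step 2: the model at a well.} By Lemma~\ref{lem:char}, the range of $\Pi$ consists of functions of $b$ with values in the exterior algebra on the $\beta_j$ and $\varepsilon_j$. We regard them as differential forms on $\C^n$, with $\beta_j=dz_j$ and $\varepsilon_j=d\bar z_j$.

Differentiate the identity $F(b,dZ(b))(s(b)\beta_I)=0$ at $p$. This shows that the first derivatives of $F(b,dZ(b))$ act by zero on cohomology. So $\Pi F(b,dZ(b))\Pi=O(|z|^2)$. The two sums in \eqref{eq:conj} compress to the Witten differential $d_q=\lambda d+dq\wedge$. Let $W=d_q+d_q^*$, where the adjoint is taken for the induced constant inner product.

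Substitute $z=\sqrt\lambda\,z'$. Then $W/\sqrt\lambda$ is independent of $\lambda$. It is globally elliptic in the sense of \cite[Section 25]{Sh}, because exterior multiplication by $i\zeta+dq(z')$ is exact for $(z',\zeta)\neq0$. So it is Fredholm, and its kernel consists of Schwartz forms. On Schwartz forms the cohomology of $d_q$ is that of the harmonic oscillator. It is spanned by the normalized Gaussian $g_0$ in degree zero. Hence
\begin{equation}\label{eq:osc}
\|zv\|+\sqrt\lambda\,\|v\|\le C\big(\|Wv\|+\sqrt\lambda\,|\langle v,g_0\rangle|\big).
\end{equation}
If $p=p_i$, then $\Pi g_i$ is a nonzero multiple of $g_0$ up to $O(\sqrt\lambda)$. We may therefore replace $g_0$ by $g_i$ in \eqref{eq:osc}.

\emph{Step 3: comparison.} Fix a small $\delta>0$. Let $\psi$ be a smooth Fourier cutoff in $b$ to frequencies at most $\delta/\lambda$. Thus
\[
\|\lambda\nabla\psi\|\le C\delta,\qquad\|(1-\psi)v\|\le C\delta^{-1}\|\lambda\nabla v\|,\qquad\|[\psi,z]\|\le C\lambda/\delta .
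\]
For $v=\psi\Pi u$ these bounds give
\[
\|u-v\|\le CT/\delta,\qquad\|z(u-v)\|\le C(r_0T+\lambda\|u\|)/\delta .
\]
Since $\Pi\fF=0$, we have $\|\psi\Pi\fD(1-\Pi)u\|\le C(\delta+r_0+\lambda)T$. Also $\Pi\fD\Pi-W$ consists of $O(|z|^2)$ and the terms coming from $E$. Therefore
\[
\|Wv\|\le C\|\fD u\|+C(\delta+r_0+\sqrt\lambda/\delta)(S+T).
\]
Inserting these inequalities into \eqref{eq:osc}, we obtain
\[
S\le C\big(\|\fD u\|+\sqrt\lambda\,|\langle u,g_i\rangle|\big)+C\Big(\delta+\frac{r_0+\sqrt\lambda}{\delta}\Big)(S+T).
\]
Choose $\delta$, then $r_0$, then $\lambda$ small, and use \eqref{eq:step1} to absorb the last term. This proves the estimate.

As a well moves, $\Pi$ has constant rank and all the data vary continuously. So the constants are locally uniform.
\end{proof}

\subsection{Construction of holomorphic functions}
We now treat the end of $B$ by scaling. Choose a neighborhood $\Omega$ of the graph whose closure is proper over $B$. We take it to be $\R_{>0}$-invariant near infinity, and narrow enough that $R(h(x))$ and $R(b)$ are comparable there. Choose $\Theta$ and $\nu$ as in \eqref{eq:thom}, equivariant near infinity. We may assume that $\Theta$ and the $g_i$ are supported in $\Omega$.

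For a large $R_1$ put
\[
\Omega_0=\Omega\cap\{R(b)<4R_1\},\qquad\Omega_j=\Omega\cap\{2^{j-2}R_1<R(b)<2^{j+2}R_1\}\quad(j\ge1).
\]
Put $\lambda_0=\lambda$ and $\lambda_j=2^{1-j}\lambda$. For $j\geq1$, scaling identifies the complex on $\Omega_j$ with the complex on $\Omega_1$ at parameter $\lambda_j$. It carries $e^{-k/\lambda}$ to a constant multiple of $e^{-k/\lambda_j}$. Let $\|u\|_{(j)}$ be the $L^2$-norm of $e^{-k/\lambda}u$ on $\Omega_j$ in this rescaled picture. On overlaps these norms are uniformly comparable. For $d=0,1$ set
\[
N_d(u)=\sup_j\,2^{jd}\|u\|_{(j)} .
\]

\begin{proposition}\label{prop:solve}
Let $\lambda$ be small. We work on $\Omega$.
\begin{enumerate}
\item Every closed $a$ of degree one with $N_1(a)<\infty$ is of the form $Du$, with $N_0(u)\le C\lambda^{-1/2}N_1(a)$. In particular, there are closed elements $\hat g_i$ with $N_0(g_i-\hat g_i)=O(\lambda^{M-1})$.
\item Every closed $a$ of degree zero with $N_0(a)<\infty$ is cohomologous to a linear combination of the $\hat g_i$.
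\end{enumerate}
\end{proposition}

\begin{proof}
We first solve approximately over a large fixed ball $B'$. Let $a$ have degree $0$ or $1$ and compact support in $Y\times B'$, with $\|a\|\le1$ and $\|Da\|\le C\lambda$. Solve the Dirichlet problem for the quadratic form of Proposition~\ref{prop:gap}. This gives $v$ with
\[
a=DD^*v+D^*Dv+\sum_ic_ig_i,\qquad\|Dv\|+\|D^*v\|\le C\lambda^{-1/2},\qquad|c_i|\le C .
\]
In degree one the $c_i$ vanish. By interior regularity, $e=D^*Dv$ is locally $L^2$. Moreover $\|De\|\le C\lambda$.

Let $\chi$ be a cutoff in $b$, multiplied by a cutoff on $Y$ with gradient at most $\lambda$. Then
\[
\|\chi e\|^2=\langle D(\chi^2e),Dv\rangle\le C\lambda^{1/2}(\|\chi e\|+1).
\]
Letting the cutoffs on $Y$ exhaust, we get $\|\chi(b)e\|\le C\lambda^{1/4}$. Take $\chi(b)=1$ on the support of $a$, and put $u=\chi D^*v$. Then
\begin{equation}\label{eq:approx}
\|u\|\le C\lambda^{-1/2},\qquad\Big\|a-Du-\chi\sum_ic_ig_i\Big\|\le C\lambda^{1/4}.
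\end{equation}

Now let $a$ be closed of degree $d$ on $\Omega$, with $N_d(a)\le1$. Write $a=\Theta a+D(\nu a)$, and split $\Theta a$ by a dyadic partition of unity in $b$. Apply \eqref{eq:approx} to the $j$-th piece at parameter $\lambda_j$. For $j\ge1$ the cutoff $\chi$ kills the $g_i$, and for $j=0$ it fixes them. Summing, we find $u$ and $c_i$ with
\[
2^{jd}\|u\|_{(j)}\le C\lambda_j^{-1/2},\qquad|c_i|\le C,\qquad N_d\Big(a-Du-\sum_ic_ig_i\Big)\le C\lambda^{1/4}.
\]

For $d=1$ the remainder is closed, and iteration gives a convergent series. This proves (1), and we obtain $\hat g_i$ by applying it to $Dg_i$. For $d=0$, replace $g_i$ by $\hat g_i$. The remainder is then closed and satisfies the same bound, so iteration proves (2).
\end{proof}

In the next statement we write $k$ and $R$ also for their pullbacks by $h$.

\begin{theorem}\label{thm:functions}
Let $k$ be a good weight with wells $p_1,\dots,p_m$, and let $\lambda$ be small.
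\begin{enumerate}
\item There are linearly independent holomorphic functions $f_1,\dots,f_m$ on $(Y,J_\lambda)$ with
\[
|f_i|\le\Big(\frac{1+R}\lambda\Big)^Ce^{k/\lambda}\ \text{ on }Y,\qquad|f_i|\ge e^{k/\lambda}\ \text{ on }h^{-1}(p_i).
\]
For the weights of Proposition~\ref{prop:weights}, this holds locally uniformly in the $p_i$.
\item The holomorphic functions that are $O((1+R)^{-l}e^{k/\lambda})$ for every $l$ form a space of dimension at most $m$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $f_i$ be the function defined by $\hat g_i$. Around a point of the graph in the rescaled $\Omega_j$, take a holomorphic coordinate polydisc of radius $\lambda_j$. On it the weight varies by a bounded factor. Dilating it to unit size changes all norms by powers of $\lambda_j$. On the unit polydisc, the function defined by a closed element is bounded at the center by the $L^2$-norm of that element. This gives the upper bound.

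Over a well, solve $Du'=Dg_i$ smoothly on such a polydisc. The solution can be taken smaller than any prescribed power of $\lambda$, relative to the weight, if $M$ is large. Both $g_i-u'$ and $\hat g_i$ are closed, and their difference is as small in $L^2$. So $f_i$ agrees with the scalar part of $g_i$ up to $O(\lambda e^{k/\lambda})$. This gives the lower bound on $h^{-1}(p_i)$. It also gives $f_i=O(\lambda e^{k/\lambda})$ over the other wells, and independence follows.

(2) Choose $\Theta'$ as in \eqref{eq:thom}, supported within distance $O(\lambda_j)$ of the graph in the rescaled $\Omega_j$. It is bounded there by a power of $\lambda_j^{-1}$. On its support, $e^{k(b)/\lambda}$ and $e^{k(h(x))/\lambda}$ are comparable. So for $f$ as in the statement, $f\Theta'$ is closed and $N_0(f\Theta')<\infty$. By Proposition~\ref{prop:solve}(2), $f$ is a linear combination of the $f_i$.
\end{proof}

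\section{Main results}
Since $X_\dR$ is normal, it has the same holomorphic functions as $Y_\dR$.

\subsection{Counting functions of exponential type}

\begin{theorem}\label{thm:count}
For every $T\ge0$ we have $\dim\cA_T=\#\{b\in B(\Z)\mid R(b)\le T\}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:convex} the right side is a finite number $m$. Choose $T<T_0<T_1$ so close to $T$ that no point of $B(\Z)$ has norm in $(T,T_1]$. Proposition~\ref{prop:weights}, for $G=R^2/2$, gives a good weight with $m$ wells. At infinity, $k/R$ is as close to $T_1$ as we wish.

By \eqref{eq:rho}, the elements of $\cA_T$ satisfy the hypothesis of Theorem~\ref{thm:functions}(2). So $\dim\cA_T\le m$. In particular, all the spaces $\cA_{T'}$ have finite dimension. Theorem~\ref{thm:functions}(1) gives $\dim\cA_{T'}\ge m$ for every $T'>T$. Since $\cA_T=\bigcap_{T'>T}\cA_{T'}$, the result follows.
\end{proof}

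\subsection{The Riemann--Hilbert map}
We need functions that are large in every direction, including the directions of singular fibers.

\begin{lemma}\label{lem:peak}
There are $a,A>0$ with the following property. For every $x\in Y_\dR$ with $\rho(x)$ large, some holomorphic $f$ satisfies $|f|\le e^{A\rho}$ everywhere and $|f(x)|\ge e^{a\rho(x)}$.
\end{lemma}

\begin{proof}
Let $R(b_0)=1$. By Lemma~\ref{lem:approx}(2), $b_0$ is $G$-integral for a potential $G=N(R^2/2+g)$ with $|g|<1/20$. Proposition~\ref{prop:weights} gives, for every $p$ in a neighborhood of $b_0$, a good weight with a well at $p$. We can arrange that
\[
k(p)>N/3,\qquad k\le N/12+CR\ \text{ on }B .
\]
Finitely many of these neighborhoods cover $\{R=1\}$.

Given $x$, put $\lambda=1/\rho(x)$ and regard $x$ as a point of $(Y,J_\lambda)$. By \eqref{eq:rho}, $p=h(x)$ lies in one of the neighborhoods. Take the function of Theorem~\ref{thm:functions}(1) for the well $p$, and multiply it by $e^{-N/6\lambda}$. The result has modulus at least $e^{N\rho(x)/6}$ at $x$. It is bounded everywhere by
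\[
\Big(\frac{1+R}\lambda\Big)^C\exp\frac{CR-N/12}{\lambda}.
\]
By \eqref{eq:rho}, this is at most $e^{A\rho}$ for a fixed $A$ once $\lambda$ is small.
\end{proof}

\begin{theorem}\label{thm:RH}
The algebra $\cA$ is a finitely generated Poisson algebra, and $X_\Bet=\Spec\cA$ has symplectic singularities. The map $\RH:X_\dR\to X_\Bet$ is proper, bimeromorphic and Poisson. It is biholomorphic if $\fc$ is the pullback of an ample class on $X$.
\end{theorem}

\begin{proof}
Rescale a point of $X_\dR$ into the compact set $\{\rho=1\}\subset\cX$ and apply Cauchy's estimates in a product chart. This shows that $\cA$ is closed under the bracket.

Let $\Phi:Y_\dR\to\C^l$ be given by a basis of $\cA_A$. In this finite-dimensional space, the functions with $|f|\le e^{A\rho}$ form a bounded set. So Lemma~\ref{lem:peak} gives, for large $\rho$,
\begin{equation}\label{eq:twosided}
c\,e^{a\rho}\le|\Phi|\le Ce^{(A+1)\rho}.
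\end{equation}
In particular, $\Phi$ is proper.

\emph{The map $\Phi$ is generically finite.} Suppose not. Its general fibers are compact subvarieties of the quasi-projective variety $\cY$. They are projective and have a fixed degree. Cutting by hyperplanes gives connected curves of bounded degree through a dense set of points. By \eqref{eq:twosided}, $\rho$ varies on each distant curve within a bounded ratio.

Choose such points whose rescalings to $\{\rho=1\}$ converge to a point of a smooth fiber $Y_b$. The rescaled curves have bounded degree and stay in a compact set. A subsequence converges to a connected effective cycle in $Y$, which must lie in $Y_b$ because $B$ is affine. The class $\fc$ has degree zero on these curves, since it is a multiple of $[\omega_\lambda]$. This contradicts the fact that $\fc$ is K\"ahler on $Y_b$.

\emph{The image is algebraic.} By Theorem~\ref{thm:count} and Lemma~\ref{lem:growth}, $\dim\cA_T=O(T^{2n})$. Since $\cA_T\cA_{T'}\subset\cA_{T+T'}$, the algebra $\cA$ has transcendence degree at most $2n$. The image of $\Phi$ is a closed analytic set of dimension $2n$. Its Zariski closure is irreducible of dimension at most $2n$, so the two coincide.

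\emph{Finite generation.} Noether normalization of the image gives a proper, generically finite map $f=(f_1,\dots,f_{2n}):X_\dR\to\C^{2n}$ with $f_i\in\cA$. By \eqref{eq:twosided}, $\log|f|$ is comparable to $\rho$ at infinity. Let $X_\dR\to M\to\C^{2n}$ be its Stein factorization. The space $M$ is normal and finite over $\C^{2n}$.

Every element of $\cA$ descends to $M$. Its characteristic polynomial over $\C^{2n}$ has entire coefficients of polynomial growth, and these are polynomials. Conversely, a holomorphic function that is integral over $\C[f]$ has exponential type. Thus $\cA$ is the integral closure of $\C[f]$ in the ring of holomorphic functions on $M$.

The Pfaffian of the matrix $(\{f_i,f_j\})$ is a nonzero element of $\cA$. Where it does not vanish, $X_\dR$ is smooth and $f$ is a local biholomorphism. Its norm is a nonzero polynomial. So $M\to\C^{2n}$ is unramified outside an algebraic hypersurface. By the Riemann existence theorem, $M$ is a normal affine variety, finite over $\C^{2n}$. A holomorphic function on $M$ that is integral over $\C[f]$ has algebraic graph, and is therefore regular. Hence $\cA=\C[M]$ and $M=X_\Bet$.

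The map $\RH$ is proper and generically finite with connected fibers, so it is bimeromorphic. It is an isomorphism over the complement of a subset of codimension two. Hence the bracket is nondegenerate on the smooth locus of $M$. Its symplectic form extends holomorphically to the resolution $Y_\dR$. So $M$ has symplectic singularities.

\emph{Ample periods.} Suppose that $\fc$ comes from an ample class on $X$ and that $\RH$ has a fiber of positive dimension. Then $Y_\dR$ contains a compact curve that is not contracted in $X_\dR$. Scale it by $t\to0$. A subsequence converges to an effective cycle in $Y$ of $\fc$-degree zero. This cycle is contracted by $\pi$. So an ample line bundle on $\cX$ has degree zero on the cycle, and hence on the original curve, which is a contradiction. Thus $\RH$ is finite and bimeromorphic, and it is biholomorphic by normality.
\end{proof}

\section{Applications to Betti moduli spaces}
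We first check that the construction recovers the usual Betti space when there is a Lax representation. Let $\Sigma$ be a smooth projective curve with a reduced divisor. We say that a Hodge family \emph{parametrizes logarithmic $\lambda$-connections} on $\Sigma$ if the following hold:
\begin{itemize}
\item it is a moduli space of such objects, possibly with parabolic structure;
\item $\C^*$ acts by rescaling the $\lambda$-connection;
\item every compact subset is the image of a compact set of parameters of a family.
\end{itemize}

\begin{proposition}\label{prop:compare}
Suppose that a Hodge family parametrizes logarithmic $\lambda$-connections. Let $M$ be the normalization of the Zariski closure of the image of $X_\dR$ in the $\mathrm{GL}_r$-character variety. If the monodromy map $X_\dR\to M$ is proper and bimeromorphic, then it equals $\RH$ followed by an algebraic isomorphism $X_\Bet\cong M$.
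\end{proposition}

\begin{proof}
A point of $X_\dR$ with $\rho=1/\lambda$ is a connection $\lambda^{-1}\nabla$, where $\nabla$ ranges over a compact family of $\lambda$-connections. By Gr\"onwall's inequality, its holonomy along a fixed loop is $O(e^{C\rho})$. Traces generate the coordinate ring of the character variety, and $\cA$ is integrally closed among holomorphic functions. So $\C[M]\subset\cA$, which gives a morphism $X_\Bet\to M$. Both spaces are Remmert reductions of $X_\dR$. Hence this morphism is biholomorphic, and so it is an isomorphism.
\end{proof}

For parabolic connections with full flags, the hypothesis on the monodromy map is the subject of \cite{In}. In the situation of the proposition, the regular functions on $M$ are characterized by their growth on the de Rham space. Theorem~\ref{thm:count} counts them by Bohr--Sommerfeld fibers of the Hitchin map.

The following consequences need no Lax representation.

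\begin{corollary}\label{cor:iso}
Let $X$ be a conical integrable system.
\begin{enumerate}
\item For a Hodge family with ample period, the affine variety $X_\Bet$ has the same analytic germs as $X$. If $X$ is smooth, then $X_\Bet$ is diffeomorphic to $X$.
\item If $X$ is smooth, then for every Hodge family $\RH$ is a symplectic resolution in the analytic category.
\item The Hilbert function $T\mapsto\dim\cA_T$ depends only on $X$ and on the restriction of $\fc$ to a smooth fiber.
\end{enumerate}
\end{corollary}

\begin{proof}
Scaling moves any point of $X_\dR$ into a product chart around a point of $X$. Conversely, every point of $X$ lies in such a chart. So $X_\dR$ and $X$ have the same germs, and they are diffeomorphic in the smooth case by Section~\ref{sec:complex}. Now (1) and (2) follow from Theorem~\ref{thm:RH}, and (3) follows from Theorem~\ref{thm:count}.
\end{proof}

\appendix
\section{Periods near singular fibers}\label{app}
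We use resolution of singularities, the monodromy theorem and the nilpotent orbit theorem in weight one \cite{Sm}. They show that a compact subset of $B$ is covered by the images of finitely many generically finite holomorphic maps $\varpi$ from closed polydiscs, with the following properties. The preimage of $B\setminus B^\circ$ lies in $\{t_1\cdots t_n=0\}$. In a flat real symplectic frame,
\[
H^{1,0}=\{(v,\tau v)\mid v\in\C^n\},\qquad\tau=\tau_0(t)+\sum_iS_i\frac{\log t_i}{2\pi\sqrt{-1}} .
\]
Here $\tau_0$ is holomorphic, the $S_i$ are real symmetric and nonnegative, and $P:=\im\tau\ge c$. Our convention is $Q((u,u'),(v,v'))=u\cdot v'-u'\cdot v$. Thus $\|\re(v,\tau v)\|^2=\bar v\cdot Pv$.

A \emph{sector} is such a polydisc in polar coordinates, with $0\le\arg t_i\le2\pi$. The flat norm is a fixed multiple of the maximum of the Euclidean norms in these frames. Relatively compact subanalytic sets have finitely many components. So only finitely many transition matrices occur between two sectors, and different covers give equivalent norms.

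\begin{proof}[Proof of Proposition~\ref{prop:periods}]
(1) Write $\eta_b=(a,\tau a)$. The vector $a$ is single-valued. It is bounded, because $R^2=\bar a\cdot Pa$ is bounded. So $a$ is holomorphic on the polydisc. The derivatives of $\eta_b$ have type $(1,0)$, which gives $(d\tau)a=0$. Taking residues,
\begin{equation}\label{eq:residue}
S_ia=0\quad\text{on }\{t_i=0\}.
\end{equation}
Hence $\eta_b$ extends continuously to each closed sector.

To find its value at a point over $b_0$, approach that point along a real analytic arc $b(s)$, $0\le s\le1$, with $b(s)\in B^\circ$ for $s>0$. If the arc is short, its preimage in $Y$ retracts by deformation onto $Y_{b_0}$. So every cycle in $Y_{b(1)}$ is joined to a cycle $\alpha_0$ in $Y_{b_0}$ by a subanalytic $2$-chain. For its slices $\alpha_s$, Stokes' theorem expresses $\int_{\alpha_s}\eta-\int_{\alpha_0}\eta$ as the integral of $\omega$ over the part of the chain above $[0,s]$. The part above $0$ contributes nothing, by Lemma~\ref{lem:fibers}(2). So the difference tends to zero, and the value is $\eta_{b_0}$. Compactness of the sectors now gives (1).

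(2) Blow up the charts further. By compactness it suffices to work near the center of a chart with $\varpi(0)=b_0$ and
\[
a-a(0)=t^m\tilde a,\qquad\varpi-b_0=t^{m'}\tilde b,\qquad\tilde a(0)\ne0,\quad\tilde b(0)\ne0 .
\]
The multi-indices $m$ and $m'$ have the same support $I$. Indeed, if $m_i'>0$, then $a$ is constant on $\{t_i=0\}$ by (1). Conversely, suppose that $m_i>0$. By \eqref{eq:lower}, $|t_j\partial_j\varpi|\le C|P|^{1/2}|t_j\partial_ja|$, and this tends to zero as $t_i\to0$. So $\varpi$ is constant on $\{t_i=0\}$. By \eqref{eq:residue}, the vector $S_i\tilde a$ is divisible by $t_i$ for $i\notin I$.

Given $t$ with nonzero coordinates, choose $j\in I$ with $|t_j|$ minimal. Follow the path that multiplies $t_j$ by $e^{-s}$. The index $j$ stays minimal along it, so it suffices to prove the inequalities at $s=0$. Below, $o(1)$ refers to $t\to0$ and is uniform in $s$. We have
\[
\theta\varpi=t^{m'}(m_j'\tilde b+t_j\partial_j\tilde b),\qquad\theta\eta_b=t^m(p,\tau p),\qquad p=m_j\tilde a+t_j\partial_j\tilde a .
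\]
The first formula gives the first two inequalities. Each $t^mS_ip$ is divisible by $t_i$, so $|\theta\sx|$ is bounded.

Write $p_s,\tau_s,P_s$ for the values at time $s$, and omit the index at $s=0$. Then $p_s-p=O(|t_j|)$, and $S_i(p_s-p)=O(|t_it_j|)$ for $i\notin I$. For $i\in I$ we have $|\log|t_i||\le|\log|t_j||$. So the $P$-norm of $p_s-p$ is $o(1)$, while the $P$-norm of $p$ is bounded below. Moreover $S_j\le CP/|\log|t_j||$. Therefore, as quadratic forms,
\[
\re(\tau_s-\tau)=o(1),\qquad\pm(P_s-P)\le o(1)(1+s)P .
\]

Let $u_s$ be $\theta\eta_b$ at time $s$. Write $(t^m/|t^m|)p_s=\alpha_s+i\alpha_s'$ with $\alpha_s,\alpha_s'$ real. A direct computation gives
\begin{align*}
Q(\re u_0,\im u_s)&=e^{-m_js}|t^m|^2\big(\alpha_0\cdot P_s\alpha_s+\alpha_0'\cdot P\alpha_s'+\alpha_0\cdot\re(\tau_s-\tau)\alpha_s'\big)\\
&=e^{-m_js}\|\theta\sx\|^2\big(1+o(1)(1+s)\big).
\end{align*}
Similarly, the Hodge norm of $\re u_s$ at time $s$ is $e^{-m_js}\|\theta\sx\|(1+o(1)(1+s))$. By (1), $\sy(b)-\sy(b_0)=\int_0^\infty\im u_s\,ds$. Integrating, we get
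\[
Q\big(\theta\sx,\sy(b)-\sy(b_0)\big)=\frac{1+o(1)}{m_j}\|\theta\sx\|^2,\qquad\Lambda=\frac{1+o(1)}{m_j}\|\theta\sx\| .
\]
This proves the last inequality.
\end{proof}

\begin{lemma}\label{lem:growth}
The number of $b\in B(\Z)$ with $R(b)\le T$ is $O(T^{2n})$ as $T\to\infty$.
\end{lemma}

\begin{proof}
By scaling, we must count the points of $\{R\le1\}$ at which $T\sy$ is integral. On each of finitely many closed sectors, $\sy$ is a bounded map to $\R^{2n}$. So only $O(T^{2n})$ of its values are relevant. This map is definable in the o-minimal structure $\R_{\mathrm{an},\exp}$ \cite{DM}. Hence its fibers have a uniformly bounded number of connected components. Since $B(\Z)$ is discrete by Lemma~\ref{lem:convex}, each component of a relevant fiber maps to a single point of $B$.
\end{proof}

\end{document}
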